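\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{remark}
\newtheorem{rem}{Remark}[section]
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\K}{\mathcal K}
\newcommand{\cO}{\mathcal O}
\newcommand{\e}{\varepsilon}
\newcommand{\vp}{\varphi}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\DeclareMathOperator{\dv}{div}

\begin{document}

\title[Failure of soliton resolution for the Zakharov system]{Failure of soliton resolution for the\\ energy critical Zakharov system}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We construct radial solutions of the 4D energy critical Zakharov system which blow up in finite time, stay bounded in the energy space, and do not resolve into solitons plus radiation. Their energy is arbitrarily close to that of the ground state $(W,W^2)$. The ion density concentrates $W^2$ at the scale $t^2$, whereas the electric field concentrates $\alpha(t)W$, and $\alpha$ takes arbitrarily prescribed complex values along a sequence of times. Unbounded amplitudes give blow up which is neither of type I nor of type II. The mechanism is the amplification of weak Schr\"odinger waves by the zero energy resonance, on time intervals too short for the density to respond. The proof needs no numerical input.
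\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

This article concerns radial solutions of the Zakharov system
\begin{equation}\label{Z}
i\partial_t\psi+\Delta\psi=-n\psi,\qquad (-\partial_t^2+\Delta)n=\Delta|\psi|^2\qquad\text{on }(0,t_0]\times\R^4 .
\end{equation}
It was derived in \cite{Z} to describe Langmuir waves in a plasma. We write the second equation as
\[
\partial_tn+\dv v=0,\qquad \partial_tv+\nabla n=\nabla|\psi|^2 ,
\]
with a radial vector field $v$. The mass $\|\psi\|_{L^2}^2$ and the energy
\[
E=\int_{\R^4}|\nabla\psi|^2-n|\psi|^2+\tfrac12n^2+\tfrac12|v|^2\,dx
\]
are conserved, and the energy space is $\mathcal H=H^1\times L^2\times L^2$. The ground states are the static solutions $(e^{i\theta}W_L,W_L^2,0)$, where
\[
W(x)=\big(1+|x|^2/8\big)^{-1},\qquad W_L(x)=L^{-1}W(x/L).
\]

Local well-posedness in $\mathcal H$ is due to \cite{BGHN,CHN1}. Solutions in the potential well below the ground state are global and scatter \cite{GN1,CHN2,CN}. For finite time blow up in dimensions two and three, see \cite{GM,Yin,Liu}. In dimension four, Krieger and Schmid \cite{KS1,KS2} constructed solutions which concentrate $(W_L,W_L^2)$ with $L=t^{\frac12+\nu}$, for large irrational $\nu$ and subject to numerical non-degeneracy assumptions. These are of \emph{type II}, that is, the energy norm stays bounded. Blow up is of \emph{type I} if this norm tends to infinity.

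It is natural to ask whether concentration of ground states accounts for all radial type II blow up. This is the soliton resolution problem for \eqref{Z}. It asks whether, as $t\to0$,
\begin{equation}\label{SR}
(\psi,n)(t)=(\psi_\infty,n_\infty)+\sum_{j=1}^N\big(e^{i\theta_j(t)}W_{L_j(t)},\,W^2_{L_j(t)}\big)+o_{\dot H^1\times L^2}(1),
\end{equation}
with $L_1\to0$ and $L_{j+1}/L_j\to0$. The analogous statement is a theorem for the radial energy critical wave equation \cite{DKM1,DKM2,JL1} and for equivariant wave maps \cite{JL2}. For the wave equation it is also known without symmetry along a sequence of times \cite{DJKM}. We show that \eqref{SR} is false, already at energies arbitrarily close to that of the ground state.

\begin{thm}\label{thm:main}
Let $(\alpha_k)_{k\ge1}$ be any sequence of complex numbers and let $\delta>0$. There are times $t_0>t_1>t_2>\dots\to0$, a radial $\psi_0$ with $\|\psi_0\|_{H^1}\le\delta$, a continuous function $\alpha:(0,t_0]\to\C$, and a radial solution $(\psi,n,v)\in C((0,t_0];\mathcal H)$ of \eqref{Z} which blows up at $t=0$, such that as $t\to0$
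\begin{align*}
&\big\|\psi(t)-\alpha(t)W_{t^2}-\psi_0\big\|_{\dot H^1}+\big\|\psi(t)-\psi_0\big\|_{L^2}\longrightarrow0,\\
&\big\|n(t)-W_{t^2}^2\big\|_{L^2}+\big\|v(t)\big\|_{L^2}\longrightarrow0 .
\end{align*}
The amplitude satisfies $\alpha(t_k)=\alpha_k$. Moreover $|\alpha(t)-1|\le|\alpha_k-1|$ if $|t-t_k|\le t_k^2$, and $\alpha(t)=1$ at all other times. The energy equals $E(W,W^2,0)+\|\nabla\psi_0\|_{L^2}^2$.
\end{thm}

\begin{cor}\label{cor:main}
\textup{(i)} Let $\alpha_k=\alpha_*$ be constant with $|\alpha_*|\ne1$. Then the solution is of type II, and no decomposition \eqref{SR} holds along any subsequence of $(t_k)$. If $\alpha_*=0$, then $\psi(t_k)$ converges strongly in $H^1$, although $n(t_k)$ concentrates.

\textup{(ii)} Let $|\alpha_k|\to\infty$. Then $(n,v)$ is bounded in $L^2$, while
\[
\liminf_{t\to0}\|\psi(t)\|_{H^1}<\limsup_{t\to0}\|\psi(t)\|_{H^1}=\infty .
\]
\end{cor}

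\begin{proof}
By orthogonality of the scales, \eqref{SR} forces $n-|\psi|^2$ to converge in $L^2$. In case (i) this function equals $(1-|\alpha_*|^2)W^2_{t_k^2}-|\psi_0|^2+o_{L^2}(1)$ at time $t_k$, which has no convergent subsequence. The other claims are read off from the theorem.
\end{proof}

\begin{rem}
Chen, Holmer and Shen \cite{CHS1,CHS2} recently disproved \emph{fixed-profile} soliton resolution for the non-radial energy critical wave equation. They use radiation packets to make a bubble move within a family of stationary solutions. We also use a sequence of small packets, but the outcome is different: our solutions are radial, and the bubble leaves the set of solitons altogether. It violates the relation $n=|\psi|^2$, which all stationary solutions satisfy, so time dependent profiles cannot repair \eqref{SR}. The behavior in (ii) is impossible for the radial energy critical wave equation in dimension three \cite{DKM2}.
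\end{rem}

\begin{rem}
Our solutions satisfy \eqref{SR} outside the intervals $|t-t_k|\le t_k^2$. Thus we do not disprove resolution along \emph{some} sequence of times. The solutions are constructed in the energy space, and we make no claim about smooth data.
\end{rem}

\section{Outline of the strategy and the principal difficulties}

At the spatial scale $L\ll1$ the density moves on the time scale $L$, and the Schr\"odinger field on the much shorter time scale $L^2$. On the latter, $\psi$ solves a \emph{linear} equation with the frozen operator $-\Delta-W_L^2$, which has the resonance $W_L$. Because of the resonance, a wave of arbitrarily small $\dot H^1$ norm can focus, become close to any given multiple of $W_L$, and disperse again. We call this a \emph{burst}. A burst changes $(n,v)$ only by about $L$. The task is to build a blow up solution which survives infinitely many bursts. There are four points.

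\begin{itemize}
\item \emph{The collapse.} We choose radiation with a suitable nonzero value at the origin, which leads to the law $\ddot L=2$. Driving a bubble by prescribed radiation goes back to Jendrej \cite{J}, and our corrected scaling parameter is modelled on \cite{JLR}. We solve from times $t_*\to0$ and pass to a limit, as in \cite{M1}. The error is controlled by combining energy and virial functionals, as in \cite{RS,J}. The virial identity is a localized member of the family in \cite{M2,GN2}.

\item \emph{The energy does not control the amplitude.} It contains an indefinite term $BG$. Here $B$ measures the deviation of the squared amplitude from $1$, and $G$ the depth of the potential well. Formally this pair has an instability on the intermediate time scale $L^{4/3}$. We avoid the spectral theory of the linearized system, which is where \cite{KS2} needs numerical information. Instead we construct a Lyapunov functional which forces $B$ and $G$ to be so small that $BG$ costs only logarithms. One unstable direction remains, and it is removed by a shooting argument as in \cite{CMM}.

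\item \emph{A burst carries far more energy than the admissible error.} It must therefore be subtracted very accurately. We subtract the exact linear scattering solution for the scale that the bubble actually has.

\item \emph{A burst multiplies the error by a large factor.} Only the error in the density is amplified, and this error is almost frozen during the burst. So it suffices to raise the tolerance by a small power of $t$ just before each burst. The bursts are so sparse that the loss is recovered before the next one.
\end{itemize}

\section{Organization of the paper}

Section~\ref{sec:lin} constructs the bursts and the radiation field. Section~\ref{sec:var} introduces the dynamical variables and the bootstrap hypotheses. Sections~\ref{sec:en}, \ref{sec:un} and \ref{sec:vir} treat the energy, the unstable mode and the scaling parameter. Theorem~\ref{thm:main} is proved in Section~\ref{sec:con}. Two technical proofs are deferred to Section~\ref{sec:tech}.

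\section{Remarks on notation}

All functions are radial, and $r=|x|$. We write $\|\cdot\|_p$ for the $L^p(\R^4)$ norm, $\|\cdot\|=\|\cdot\|_2$, and $\|\cdot\|_{r>R}$ for the $L^2$ norm on $\{r>R\}$. We put $\la f,g\ra=\int fg$, without complex conjugation. We use freely that $L^{4/3}\subset\dot H^{-1}$ and that, for $f\in\dot H^1$ and $R\ge0$,
\[
\|f/r\|_{r>R}+\|f\|_{L^4(r>R)}+\|rf\|_{L^\infty(r>R)}\le C\|\nabla f\|_{r>R}.
\]
The cutoff $\chi$ is smooth and non-increasing in $r$, with $\chi=1$ for $r\le1$ and $\chi=0$ for $r\ge2$. The smooth non-decreasing function $\vartheta$ equals $0$ on $(-\infty,0]$ and $1$ on $[1,\infty)$.

Let $\Lambda=1+x\cdot\nabla$ and $H_L=-\Delta-W_L^2$, so that $H_LW_L=0$. Let $\Gamma[n]=xr^{-4}\int_0^rn(s)s^3ds$. Then $\dv\Gamma[n]=n$ and $\|\Gamma[n]/r\|\le C\|n\|$. Set
\[
Z=W\Lambda W,\qquad \K=xW^2-2\Gamma[W^2],\qquad (Z_L,\K_L)=L^{-2}(Z,\K)(x/L),
\]
and $\kappa=\|\K\|^2$, $\kappa_1=\|\nabla W^2\|^2$, $\mathsf c=\kappa/\int W^3$. Then
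\begin{equation}\label{id}
\begin{gathered}
\dv\K_L=-\partial_LW_L^2=\tfrac2LZ_L=\tfrac1L(x\cdot\nabla+2)W_L^2,\\
\la Z_L,W_L^2\ra=\la\K_L,\nabla W_L^2\ra=0,\qquad \mathsf c\textstyle\int W_L^3=\kappa L .
\end{gathered}
\end{equation}
We write $\ell=\log(1/t)$. Since $|\K|\lesssim\la r\ra^{-3}\log(2+r)$, for $L\sim t^2$ and $L\le R\le1$ we have
\begin{equation}\label{tail}
\|\nabla W_L\|_{r>R}\lesssim\tfrac LR,\quad \|\K_L\|_{r>R}\lesssim\tfrac{\ell L}R,\quad
\|W_L^2\|_{r>R}+\big\|\tfrac1r\Gamma[W_L^2]\big\|_{r>R}\lesssim\tfrac{\ell L^2}{R^2}.
\end{equation}

We fix $\gamma=1/50$ and $\eta=1/1000$. We choose $\delta_0\le\delta/3$ smaller than an absolute constant, and then $t_0$ small in terms of $\delta_0$. The letters $c,C$ denote absolute constants. Implicit constants in $\lesssim$ and $O(\cdot)$ may depend on $\delta_0$, but not on $t$ or on the parameters $m,k,\sigma$ below.

\section{The linear propagator and the radiation field}\label{sec:lin}

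\subsection{Basic spectral theory}

By stereographic projection, the eigenvalues of $-\Delta f=\lambda W^2f$ on $\dot H^1(\R^4)$ are $\frac12(j+1)(j+2)=1,3,6,\dots$. The first two radial eigenfunctions are $W$ and $\Lambda W$. Expanding in eigenfunctions, we find that if $\la z,W_L^3\ra=0$ and $\la y,Z_L\ra=0$, then
\begin{equation}\label{coer}
\la H_Lz,\bar z\ra\ge\tfrac23\|\nabla z\|^2,\qquad |\la yW_L,z\ra|^2\le\tfrac15\|y\|^2\la H_Lz,\bar z\ra .
\end{equation}
For the second bound, note that the $\Lambda W$ component of $z$ does not contribute to the left side.

We recall the distorted Fourier transform of $H_1$ from \cite[Section 5]{KST}, see also \cite{KS2}. Let $\phi(r;\xi)$ be the smooth solution of $H_1\phi=\xi^2\phi$ with $\phi(0;\xi)=1$. These functions diagonalize $H_1$ on radial $L^2$, with a smooth positive spectral density on $(0,\infty)$ and no point spectrum. Hence the wave packets
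\[
\zeta_f(s,x)=\int_0^\infty e^{-is\xi^2}\phi(r;\xi)f(\xi)\,d\xi,\qquad f\in C_c^\infty(0,\infty),
\]
solve $i\partial_s\zeta=H_1\zeta$, and their values at $s=0$ are dense in radial $H^1$. For $r\ge\frac12$ and $\xi$ in a compact subset of $(0,\infty)$,
\begin{equation}\label{jost}
\phi(r;\xi)=\sum_\pm c_\pm(\xi)\,r^{-3/2}e^{\pm ir\xi}p_\pm(r,\xi),\qquad|\partial_r^j\partial_\xi^ip_\pm|\le C_{ij}r^{-j},
\end{equation}
where $c_\pm$ are smooth and non-vanishing, and $p_\pm\to1$ as $r\to\infty$. We denote the corresponding objects for $-\Delta$ by $\phi^0,c^0_\pm,p^0_\pm$. As $W^2$ is a symbol of order $-4$, the Volterra equation for $p_\pm$ shows that $p_\pm-p_\pm^0$ obeys the bounds in \eqref{jost} with an extra factor $r^{-3}$.

\subsection{Amplification by the resonance}

\begin{lem}\label{lem:amp}
Let $\delta'>0$. There are a free wave $\zeta^{\rm in}$, solutions $\zeta^\rho$ of $i\partial_s\zeta^\rho=H_\rho\zeta^\rho$ depending continuously on $\rho\in[\frac12,2]$, a continuous function $A$, and $K\ge1$, with the following properties.

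\textup{(a)} We have $|A(s)|\le A(0)=1$, $|A(s)|\le K\la s\ra^{-1}$ and $\|\nabla\zeta^{\rm in}\|\le\delta'$. If $\rho$ is close enough to $1$, then
\[
\sup_s\big\|\nabla\big(\zeta^\rho(s)-A(s/\rho^2)W_\rho\big)\big\|\le\delta' .
\]

\textup{(b)} Let $\Phi(s,x)=\la s\ra^{-2}\mathbf 1_{|s|/K\le r\le K|s|}+(\la s\ra+r)^{-200}$. All derivatives of order at most $4$ of $\zeta^{\rm in}$ and $\zeta^\rho$ are bounded by $K\Phi$. For $s\le0$, those of $\zeta^\rho-\zeta^{\rm in}$ are bounded by $K\la s\ra^{-3}\Phi$.
\end{lem}

\begin{proof}
By density choose $f$ with $\|\nabla(\zeta_f(0)-W)\|\le\delta''$, where $\delta''\ll\delta'$ is small. Since $H_1W=0$, the conserved quantity $\la H_1\zeta_f,\bar\zeta_f\ra$ is at most $\delta''^2$. Write $\zeta_f(s)=A(s)W+\zeta^\perp(s)$ with $\la\zeta^\perp,W^3\ra=0$. Then $|A(0)|\ge\frac12$, and \eqref{coer} gives $\|\nabla\zeta^\perp(s)\|\le2\delta''$ for all $s$. Stationary phase in \eqref{jost} gives the bounds of (b) for $\zeta_f$, so that $|A(s)|\le C\|\zeta_f(s)\|_4=O(1/|s|)$. Translate time to a maximum point of $|A|$ and divide by the value of $A$ there. This preserves the class of wave packets and achieves $|A|\le A(0)=1$.

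Now define
\begin{align*}
\zeta^\rho&=\int e^{-is\xi^2}\phi(r/\rho;\rho\xi)\frac{c_-(\xi)}{\rho^{3/2}c_-(\rho\xi)}f(\xi)\,d\xi,&
\zeta^{\rm in}&=\int e^{-is\xi^2}\phi^0(r;\xi)\frac{c_-(\xi)}{c^0_-(\xi)}f(\xi)\,d\xi .
\end{align*}
The phases $-s\xi^2\pm r\xi$ are stationary only for $r\sim|s|$, and for $s<0$ only with the minus sign. The amplitudes belonging to that sign differ by a factor $O(r^{-3})$. This proves (b). Letting $s\to-\infty$ gives $\|\nabla\zeta^{\rm in}\|^2=\la H_1\zeta_f,\bar\zeta_f\ra\le4\delta''^2$. Finally, $\rho\,\zeta^\rho(\rho^2s,\rho x)=\zeta_{f_\rho}(s,x)$ with $f_\rho\to f$ in $C_c^\infty$ as $\rho\to1$. Since $e^{-isH_1}$ is uniformly bounded on $H^1$, (a) follows.
\end{proof}

\subsection{The radiation field}\label{sec:rad}

For each $k$ apply Lemma~\ref{lem:amp} with $\delta'=2^{-k}\delta_0/(1+|\alpha_k-1|)$, and call the resulting amplitude $A_k$. We choose $t_1,t_2,\dots$ successively very small, as specified in Section~\ref{sec:techrad}. In particular $t_{k+1}\le t_k^2$, and $t_0=2t_1$. Put
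\[
s_k=\frac{t-t_k}{t_k^4},\qquad \zeta_k^\bullet(t,x)=(\alpha_k-1)\,t_k^{-2}\zeta^\bullet(s_k,x/t_k^2),\qquad\bullet\in\{{\rm in},\rho\}.
\]
Choose $r_0$ with $2\mathsf c\|\chi(\cdot/r_0)\|_{H^1}\le\delta_0$, and set
\[
\psi^{\rm b}=\mathsf c'e^{it\Delta}\chi(\cdot/r_0),\qquad \mathsf c'=\mathsf c-\sum_k\zeta_k^{\rm in}(0,0),\qquad\psi_0=\psi^{\rm b}(0)+\sum_k\zeta_k^{\rm in}(0).
\]
For small $t_k$ we have $|\mathsf c'|\le2\mathsf c$ and $\|\psi_0\|_{H^1}\le3\delta_0$. Define
\[
d_k=t_k^{2+\gamma},\quad I_k=[t_k-d_k,t_k+d_k],\quad t_k^-=t_k-2d_k,\quad\vartheta_k(t)=\vartheta\big((t-t_k^-)/d_k\big).
\]

Fix $m\ge1$ and $t_*=t_m/2$. Given numbers $L_k=\rho_kt_k^2$ with $|\rho_k-1|\le t_k^{1/4}$, let
\begin{equation}\label{psistar}
\zeta_k=(1-\vartheta_k)\zeta_k^{\rm in}+\vartheta_k\zeta_k^{\rho_k},\qquad\psi^*=\psi^{\rm b}+\sum_{k\le m}\zeta_k,\qquad F=|\psi^*(0)|^2 .
\end{equation}
Then $i\partial_t\psi^*+\Delta\psi^*=-S$, where
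\[
S=\sum_{k\le m}S_k,\qquad S_k=\vartheta_kW_{L_k}^2\zeta_k^{\rho_k}-i\vartheta_k'(\zeta_k^{\rho_k}-\zeta_k^{\rm in}).
\]
On $I_k$ we separate the active burst and set $\psi^\circ=\psi^*-\zeta_k$, $S^\circ=S-S_k$, $\omega=\la s_k\ra^{-1}$. Outside these intervals we set $\psi^\circ=\psi^*$, $S^\circ=S$, $\omega=0$. Note that
\begin{equation}\label{om}
\int_{t_*}^t\omega\,dt'\lesssim\ell t^4 .
\end{equation}

\begin{lem}\label{lem:rad}
For $t\in[t_*,t_0]$ we have $\|\psi^\circ\|_{H^1}\le C\delta_0$ and $\|\psi^\circ\|_\infty+\|F\|_{H^2\cap W^{2,\infty}}\lesssim1$. Moreover, with time derivatives taken piecewise,
\begin{align}
&|\psi^\circ-\mathsf c|+r|\nabla\psi^\circ|\lesssim t,\quad|\nabla\psi^\circ|+|\partial_t\psi^\circ|\lesssim1\qquad\text{for }r\le\sqrt t,\label{B1}\\
&\int_{t_*}^t\|\nabla(|\psi^*|^2-F)\|\,dt'\lesssim\ell^2t^2,\qquad\int_{t_*}^tt'^{3/2}\|\partial_t\psi^\circ\|_\infty dt'\lesssim\ell^2t^{3/2-\gamma},\label{B2}\\
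&\|S^\circ\|_{4/3}+\|rS^\circ\|\lesssim t^5,\qquad\int_{t_*}^t\|\partial_tS^\circ\|_{4/3}dt'\lesssim t^3 .\label{B3}
\end{align}
On $I_k$ we have $\|\zeta_k\|_{H^1}\lesssim\ell$, $\|\zeta_k\|\lesssim\ell t^2$ and, for $f\in\{\zeta_k,t^4\partial_t\zeta_k\}$,
\begin{equation}\label{B4}
\|f\|_4+\|rf\|_\infty+t^2\|\nabla f\|_4\lesssim\ell\omega,\qquad t^2\|f\|_\infty\lesssim\ell\omega^2 .
\end{equation}
\end{lem}

The proof is in Section~\ref{sec:techrad}.

\section{The dynamical variables and their equations}\label{sec:var}

\subsection{The decomposition}

Consider a radial $H^\infty$ solution on $[t_*,T]$ such that $n(t)$ is close to $W_{t^2}^2$ in $L^2$. By the implicit function theorem there is a unique $L(t)$ near $t^2$ with
\[
n=W_L^2+y,\qquad\la y,Z_L\ra=0 .
\]
In \eqref{psistar} we use the predicted scale
\begin{equation}\label{Lk}
L_k=L(t_k^-)+t_k^2-(t_k^-)^2 .
\end{equation}
Thus $\psi^*(t)$ only involves the solution at times $\le t$. Put $\vp=\psi-\psi^*$ and $u=v-t\nabla F$. Then
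\begin{equation}\label{sys}
\begin{gathered}
i\partial_t\vp+\Delta\vp+n\vp=-\mathcal S,\qquad\mathcal S=n\psi^*-S,\\
\partial_tn+\dv u=e:=-t\Delta F,\qquad\partial_tu=\nabla(|\psi|^2-F-n).
\end{gathered}
\end{equation}
Here $\|e\|+\|e\|_\infty\lesssim t$. Outside the intervals $I_k$ we have $\mathcal S=n\psi^\circ-S^\circ$, while on $I_k$
\[
\mathcal S=n\psi^\circ-S^\circ+\tilde y\zeta_k,\qquad\tilde y=n-W_{L_k}^2 .
\]
We decompose further
\[
\vp=aW_L+z,\quad\la z,W_L^3\ra=0,\qquad u=b\K_L+q,\quad\la q,\K_L\ra=0,
\]
with $a\in\C$ and $b\in\R$. We set
\begin{gather*}
B=|a|^2-1,\qquad g=\la y,W_L^2\ra,\qquad G=g+\kappa L,\qquad P=L\la u,\nabla W_L^2\ra,\\
X^2=\|y\|^2+\|q\|^2+\|\nabla z\|^2+L|a-1|^2,\\
\mathcal Q=\la H_Lz,\bar z\ra-2\Re\la yW_L,z\ra+\tfrac12\|y\|^2+\tfrac12\|q\|^2+\kappa L|a-1|^2 .
\end{gather*}
By \eqref{id} and \eqref{coer},
\begin{equation}\label{Q}
|P|\le CX,\qquad cX^2\le\mathcal Q\le CX^2,\qquad\mathcal Q\ge\tfrac3{10}\|y\|^2 .
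\end{equation}

\subsection{Two functionals}

\emph{The unstable mode.} Let $R_0=t^{4/3}$ and
\[
\Theta_0=\chi(x/R_0)W_L,\qquad\Theta_1=\Theta_0-c_0(t)\big(\chi(x/2R_0)-\chi(x/R_0)\big)W_L,
\]
where $c_0\sim\ell$ is determined by $\la\Theta_1,W_L\ra=0$. With $\mu=\ell^{-3}t^{-4/3}$ put
\[
J=\Im\la\vp,\Theta_1\ra,\qquad\mathcal M=G\big(\kappa_1^{-1}LP+\mu J\big),\qquad\mathcal N=\mathcal M+\int_{t_*}^tt'^2\omega\,dt' .
\]

\emph{The virial.} Fix a smooth compactly supported $\theta$ with $0\le\theta\le1$, $\theta=1$ for $r\le1$, and $|(r\partial_r)^j\theta|\le\delta_0$ for $j=1,2,3$. Let $R_1=t^{9/8}$, $R_2=t^{1/2+\gamma}$ and $\chi_j=\theta^2(x/R_j)$. Set
\begin{gather*}
\Xi=\chi_1(xn-2\Gamma[n]),\qquad V_1=\la\Xi,u\ra,\qquad V_2=\Im\int\chi_2\,\bar\vp\,x\cdot\nabla\vp,\\
V=V_1+V_2+2\Im\la\vp,\Theta_2\ra+\kappa_1^{-1}LP\big(g+\tfrac12G\big),\qquad\Theta_2=\chi(x/R_2)W_L .
\end{gather*}
Let $\Psi$ be the decaying function with $\nabla\Psi=\K$, so that $|\Psi|\lesssim\la r\ra^{-2}\log(2+r)$. The corrected parameters and the energy defect are
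\[
\tilde L^2=L^2+\tfrac2\kappa\la y,\chi\Psi(\cdot/L)\ra,\qquad\tilde b=\frac V{\kappa\tilde L},\qquad D=2\kappa\tilde L-\tfrac\kappa2\tilde b^2 .
\]

\subsection{Initial data and bootstrap hypotheses}

The tolerance is
\[
\e(t)=t\Big(t^{9/20}+\sum_kt_k^{2/5}\vartheta_k(t)\Big).
\]
The function $\e/t$ is non-decreasing, and
\begin{equation}\label{eps}
t^{1.45}\le\e\lesssim t^{1.4},\qquad\dot\e\lesssim t^{-2.1}\e,\qquad\e(t_k^-)\lesssim t^{1/20}\e(t)\ \text{ for }t\in I_k .
\end{equation}
Put $\tau=\ell^{3/2}t^{8/3}$. For $\sigma\in[-1,1]$ we prescribe at $t=t_*$ the smooth data
\begin{equation}\label{data}
\begin{gathered}
L=t_*^2,\qquad\vp=\chi W_L,\qquad y=(\sigma G_*-\kappa L)\|W\|_4^{-4}W_L^2,\\
u=2t_*\K_L+\sigma P_*\kappa_1^{-1}L\nabla W_L^2,\qquad P_*=\e/\ell,\quad G_*=\kappa_1\ell^{7/2}t_*^{2/3}\e .
\end{gathered}
\end{equation}
At this time $b=2t_*$, $G=\sigma G_*$, $P=\sigma P_*$, $J=0$, $a=1+O(L^4)$, $X\lesssim\e/\ell$ and $\mathcal N=\sigma^2\ell\tau\e^2$. The bootstrap hypotheses on $[t_*,T]$ are
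\begin{align}
&|L-t^2|\le t\e,\quad|b-2t|\le\e,\quad X\le t^{-\eta}\e,\quad|G|\le t^{2/3-\eta}\e,\quad D\le\e^2,\label{A1}\\
&|\mathcal N|\le\ell\tau\e^2 .\label{A2}
\end{align}
We assume \eqref{A1} until the end of Section~\ref{sec:vir}, and \eqref{A2} only where stated. It follows that $|\rho_k-1|\le t_k^{1/4}$ and
\[
X\le t^{1.39},\quad|a-1|\le t^{0.39},\quad|G|\le t^{2.06},\quad-Ct^2\le g\le0,\quad\|u\|\lesssim t .
\]
We write $\cO$ for any quantity which is $O(t^\eta\e^2)$. By \eqref{eps}, the quantities
\begin{equation}\label{negl}
\ell^Ct^{1.46}X,\qquad\ell^Ct^{0.01}X^2,\qquad\ell^Ct^{2.91}
\end{equation}
are all $\cO$. The integral of $\cO/t$ over $[t_*,t]$ is $\cO$. So is a sum of one term $\cO$ from each burst preceding $t$.

\subsection{The equations for the parameters}

\begin{lem}\label{lem:mod}
We have $\partial_ty=-\dv(u-\dot L\K_L)+e$, and
\begin{gather}
|\dot L-b|+\|u-\dot L\K_L\|\lesssim X+t^3,\label{M1}\\
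L\dot g=P+O(t^3),\qquad L\dot G=P+O(t^3),\label{M2}\\
L\dot P=\kappa_1B+O(X+t^2+\ell^2\omega).\label{M3}
\end{gather}
\end{lem}

\begin{proof}
The first identity follows from \eqref{id}. Differentiating $\la y,Z_L\ra=0$ gives
\[
\tfrac2L\|Z\|^2(\dot L-b)=-\la q,\nabla Z_L\ra-\la e,Z_L\ra-\dot L\la y,\partial_LZ_L\ra,
\]
whence \eqref{M1}. Next $g=\la n,W_L^2\ra-\|W\|_4^4$, and $\la n,\partial_LW_L^2\ra=-\frac2L\la n,Z_L\ra=0$. So $L\dot g=P+L\la e,W_L^2\ra$, which gives \eqref{M2}. Finally
\[
L\dot P=L^2\la n-|\psi|^2+F,\Delta W_L^2\ra+O(|\dot L|\|u\|),\qquad n-|\vp|^2=-BW_L^2+O_{L^2}(X).
\]
The terms containing $\psi^*$ or $F$ contribute $O(L\|\psi^*\|_\infty+L^2\|\psi^*\|_\infty^2+L^2)$. By Lemma~\ref{lem:rad} this is $O(t^2+\ell^2\omega)$.
\end{proof}

The next lemma is where the jump of the tolerance before $I_k$ is used.

\begin{lem}\label{lem:frozen}
On $I_k$ we have $\|\tilde y\zeta_k\|_{\dot H^{-1}}+t^4\|\tilde y\,\partial_t\zeta_k\|_{\dot H^{-1}}\lesssim t^{8\eta}\e\,\omega$.
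\end{lem}

\begin{proof}
Let $f$ be as in \eqref{B4}. Split $y$ at the frequency $\lambda=t_k^{-2-\gamma/2}$, so that $\tilde y=y_{\rm lo}+y_{\rm hi}+(W_L^2-W_{L_k}^2)$. By Lemma~\ref{lem:mod} and \eqref{eps},
\[
\|y_{\rm lo}(t)\|\lesssim\|y(t_k^-)\|+d_k(\lambda t^{-\eta}\e+t)\lesssim t^{9\eta}\e .
\]
We then use $\|y_{\rm lo}f\|_{4/3}\le\|y_{\rm lo}\|\|f\|_4$. Next, $y_{\rm hi}=\dv h$ with $\|h\|\lesssim X/\lambda$, and therefore
\[
\|y_{\rm hi}f\|_{\dot H^{-1}}\lesssim\|h\|\big(\|f\|_\infty+\|\nabla f\|_4\big)\lesssim t^{9\eta}\e\,\ell\omega .
\]
Finally $\dot L=2t+O(t^{-\eta}\e)$, so \eqref{Lk} gives $|L-L_k|\lesssim t^5|s_k|+d_kt^{-\eta}\e$. Hence
\[
\|(W_L^2-W_{L_k}^2)f\|_{4/3}\lesssim|L-L_k|\,\|f\|_\infty\lesssim(t^3+t^{\gamma-\eta}\e)\,\ell\omega .\qedhere
\]
\end{proof}

\begin{lem}\label{lem:test}
For $(\Theta,R)$ equal to $(\Theta_0,R_0)$, $(\Theta_1,R_0)$ or $(\Theta_2,R_2)$,
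\begin{equation}\label{M4}
\frac d{dt}\la\vp,\Theta\ra=i\big(ag+\kappa L+\la yW_L,z\ra\big)+O\Big(\frac{\ell L}RX+\ell^2t^3+\e\omega\Big).
\end{equation}
In particular, for $j=0,1$,
\begin{equation}\label{M5}
\frac d{dt}\la\vp,\Theta_j\ra=iG+O\big(\ell t^{2/3}X+\ell^2t^3+\e\omega\big).
\end{equation}
\end{lem}

\begin{proof}
In each case $\Theta=W_L$ for $r\le R$, $\Theta=0$ for $r\ge4R$, and $|\Theta|+r|\nabla\Theta|+t|\partial_t\Theta|\lesssim\ell W_L$. Thus $\|\nabla(\Theta-W_L)\|\lesssim\ell L/R$. By \eqref{sys},
\[
\frac d{dt}\la\vp,\Theta\ra=-i\la z,H_L(\Theta-W_L)\ra+i\la y\vp+\mathcal S,\Theta\ra+\la\vp,\partial_t\Theta\ra .
\]
The first term is $O(\ell LX/R)$. With the same error, $\la y\vp,\Theta\ra=ag+\la yW_L,z\ra$. By \eqref{B1} and \eqref{id},
\[
\la n\psi^\circ,\Theta\ra=\kappa L+O(\ell t^3+\ell L^3R^{-2}+\ell^2LX).
\]
The rest of $\mathcal S$ contributes $O(t^5+\e\omega)$, by \eqref{B3} and Lemma~\ref{lem:frozen}. The last term is $O(\ell t^{-1}(\ell L^2+LRX))$ by Hardy's inequality, and $R^2\le t$. This proves \eqref{M4}. For \eqref{M5} note that $ag+\kappa L=G+(a-1)g=G+O(tX)$.
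\end{proof}

\begin{lem}\label{lem:size}
We have $\tilde L=L+\cO$, $\tilde b=b+\cO/t$ and $\frac d{dt}\tilde L=\tilde b+\cO/t$. In particular $D=2\kappa L-\frac\kappa2b^2+\cO$.
\end{lem}

\begin{proof}
We have $\Xi=\chi_1L\K_L+\chi_1(xy-2\Gamma[y])$ and $\la L\K_L,u\ra=\kappa Lb$. By \eqref{tail},
\[
|V_1-\kappa Lb|\lesssim\ell Lt^{7/8}(X+\ell t^{15/8})+X(\ell^2tL+R_1X).
\]
Since $W_L$ is real, $|V_2|\lesssim LR_2X+R_2^2X^2$. The other two terms of $V$ are $O(\ell L^2+LR_2X+t^4X)$. By \eqref{negl}, $V=\kappa Lb+t\cO$.

Next $\|\chi\Psi(\cdot/L)\|\lesssim\ell^2L^2$, so $\tilde L=L+\cO$ and $\tilde b=b+\cO/t$. Also $\nabla(\chi\Psi(\cdot/L))=L\K_L+O_{L^2}(\ell L^2)$. Lemma~\ref{lem:mod} therefore gives
\[
\frac d{dt}\la y,\chi\Psi(\cdot/L)\ra=\kappa L(b-\dot L)+O(\ell^2t^3X+\ell^2t^5).
\]
Hence $\frac\kappa2\frac d{dt}\tilde L^2=\kappa Lb+t\cO=V+t\cO$.
\end{proof}

\section{The energy estimate}\label{sec:en}

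\begin{prop}\label{prop:en}
We have $\|\vp\|\lesssim t^{3/2}$ and
\begin{equation}\label{E}
|\mathcal Q-BG-D|\le C\delta_0X^2+\e^2/\ell .
\end{equation}
\end{prop}

\begin{proof}
By \eqref{sys}, Lemma~\ref{lem:rad} and Lemma~\ref{lem:frozen},
\[
\frac d{dt}\|\vp\|^2\le2|\la\mathcal S,\bar\vp\ra|\lesssim t^2+X\|\vp\|+\e\omega .
\]
As $\|\vp(t_*)\|\lesssim\ell t_*^2$, the first claim follows. Now define
\[
\mathcal E=\int\Big(|\nabla\vp|^2-n|\vp|^2+\tfrac12n^2+\tfrac12|u|^2\Big)-2\Re\la\mathcal S,\bar\vp\ra-\tfrac12\|W\|_4^4 ,
\]
and let $\mathcal E^\circ$ be the same expression with $n\psi^\circ-S^\circ$ in place of $\mathcal S$.

\textbf{Step 1}: \emph{expansion of $\mathcal E^\circ$.} By Lemma~\ref{lem:rad} we have $\int W_L^3\psi^\circ=\kappa L+O(t^3)$, $\|W_L\psi^\circ\|\lesssim\ell L$ and $\|\psi^\circ\|_4\le C\delta_0$. Hence $\la n\psi^\circ-S^\circ,\bar\vp\ra$ differs from $\kappa L\bar a$ by at most $C\delta_0X^2+\cO$. Moreover
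\[
\int y|\vp|^2=|a|^2g+2\Re\la yW_L,z\ra+\cO,\qquad 2\Re a=2+B-|a-1|^2 .
\]
Using $H_LW_L=0$ and Lemma~\ref{lem:size}, we obtain
\[
|\mathcal E^\circ-(\mathcal Q-BG-D)|\le C\delta_0X^2+\cO .
\]
At $t_*$ the data \eqref{data} therefore give $|\mathcal E^\circ|\lesssim\e^2/\ell^2$. It remains to show that $\mathcal E^\circ(t)-\mathcal E^\circ(t_*)=\cO$.

\textbf{Step 2}: \emph{the regular terms.} From \eqref{sys} one computes
\[
\dot{\mathcal E}=\big\la e,n-|\vp|^2-2\Re(\psi^*\bar\vp)\big\ra+\big\la u,\nabla(|\psi^*|^2-F)\big\ra-2\Re\la n\partial_t\psi^*-\partial_tS,\bar\vp\ra .
\]
The first term is $O(tX+t^{5/2})=\cO/t$. By \eqref{B2}, the integral of the second is $O(\ell^2t^3)$. In the third we first consider $n\partial_t\psi^\circ-\partial_tS^\circ$. The part of $W_L^2$ in $r\le\sqrt t$ contributes $O(L)=\cO/t$, by \eqref{B1}. The rest of $n$ has $L^2$ norm $O(X+t^3)$. Thus by \eqref{B2} and $\|\vp\|\lesssim t^{3/2}$ it contributes $O(\ell^2t^{3/2-\gamma-\eta}\e)=\cO$ after integration. The term $\partial_tS^\circ$ is covered by \eqref{B3}.

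\textbf{Step 3}: \emph{the bursts.} On $I_k$ we have $\mathcal E^\circ-\mathcal E=2\Re\la\tilde y\zeta_k,\bar\vp\ra$. At the endpoints of $I_k$ this is $O(\e t^{2-\gamma})=\cO$, by Lemma~\ref{lem:frozen}. The remaining contribution to $\frac d{dt}\mathcal E^\circ$ is twice the real part of
\begin{equation}\label{work}
\frac d{dt}\la\tilde y\zeta_k,\bar\vp\ra-\la\tilde y\,\partial_t\zeta_k,\bar\vp\ra .
\end{equation}
Insert $\vp=aW_L+z$. By Lemma~\ref{lem:frozen} and \eqref{om}, the integral of the $z$ part is $O(\ell t^{7\eta}\e^2)=\cO$. The $aW_L$ part of \eqref{work} equals
\[
\bar a\la\partial_tn,\zeta_kW_L\ra+\la\tilde y\zeta_k,\partial_t(\bar aW_L)\ra .
\]
The first term is $O(\|u\|\|\nabla(\zeta_kW_L)\|+\|e\|\|\zeta_k\|_4)=O(\ell\omega/t)$, and its integral is $O(\ell^2t^3)$. For the second, \eqref{sys} gives $\|\partial_t\vp\|_{\dot H^{-1}}\lesssim t^{-\eta}\e$. Since $a=\|W\|_4^{-4}\la\vp,W_L^3\ra$, we get
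\[
\|\nabla\partial_t(aW_L)\|\lesssim L^{-2}t^{-\eta}\e+t^{-1}\lesssim t^{-4-\eta}\e .
\]
By Lemma~\ref{lem:frozen} and \eqref{om}, the integral of the second term is again $O(\ell t^{7\eta}\e^2)$.
\end{proof}

For small $\delta_0$, \eqref{E}, \eqref{Q} and $D\le\e^2$ imply
\begin{equation}\label{E2}
BG\ge cX^2-2\e^2 .
\end{equation}

\section{Control of the unstable mode}\label{sec:un}

Let $Y^2=X^2+\mu G^2$.

\begin{lem}\label{lem:lyap}
We have $\dot{\mathcal N}\ge cY^2-3\e^2$ and $|\mathcal N|\lesssim\tau(Y^2+\e^2)$. At any time with $|\mathcal N|=\ell\tau\e^2$ we have $G\ne0$ and $\dot{\mathcal N}>\big|\frac d{dt}(\ell\tau\e^2)\big|$.
\end{lem}

\begin{proof}
By \eqref{M2} and \eqref{M3},
\[
\frac d{dt}\big(\kappa_1^{-1}LPG\big)=\kappa_1^{-1}P^2+BG+\cO+O(\ell^2|G|\omega).
\]
Since $\la\Theta_1,W_L\ra=0$, we have $|J|=|\Im\la z,\Theta_1\ra|\lesssim\ell LR_0X\lesssim\ell t^{10/3}X$. By \eqref{M5} and \eqref{M2},
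\[
\frac d{dt}(\mu GJ)=\mu G^2+O\Big(\mu|G|(\ell t^{2/3}X+\ell^2t^3+\e\omega)+\ell^{-2}X^2\Big)+\cO .
\]
As $\mu\ell^2t^{4/3}=1/\ell$, this is at least $\frac12\mu G^2-O(X^2/\ell)-O(\mu|G|\e\omega)-\cO$. The two terms containing $\omega$ add up to at most $t^2\omega$. Together with \eqref{E2} this gives the first claim.

Next $|\mathcal M|\lesssim t^2X|G|\le t^2\mu^{-1/2}Y^2=\tau Y^2$. Also $|\mathcal N-\mathcal M|\lesssim\ell t^6\ll\tau\e^2$ by \eqref{om}. If $|\mathcal N|=\ell\tau\e^2$, then $\mathcal M\ne0$, so $G\ne0$. Moreover $Y^2\gtrsim\ell\e^2$, and hence $\dot{\mathcal N}\gtrsim\ell\e^2$. On the other hand $|\frac d{dt}(\ell\tau\e^2)|\lesssim\ell\tau t^{-2.1}\e^2\ll\e^2$.
\end{proof}

\begin{prop}\label{prop:point}
Assume also \eqref{A2}. Then
\[
X\lesssim\ell^C\e,\qquad|G|\lesssim\ell^Ct^{2/3}\e,\qquad|B|\lesssim\ell^Ct^{-2/3}\e .
\]
\end{prop}

\begin{proof}
Let $I=[t-\tau(t),t]\cap[t_*,T]$. By Lemma~\ref{lem:lyap} and \eqref{A2}, $\int_IY^2\lesssim\ell\tau\e^2$, so that $\int_IX\lesssim\ell\tau\e$. Put
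\[
N_0=\la W_L,\Theta_0\ra\sim\ell t^4,\qquad\beta=N_0^{-1}\Re\la\vp,\Theta_0\ra-1 .
\]
We have $|\la z,\Theta_0\ra|\lesssim LR_0X$ and $|a-1|^2\le X^2/L\le t^{-2/3}X$. Hence
\begin{equation}\label{Bbeta}
B=2\beta+O(t^{-2/3}X).
\end{equation}
The main term in \eqref{M5} is purely imaginary, and $|\dot N_0|\lesssim N_0/t$. Therefore
\[
|\dot\beta|\lesssim t^{-10/3}X+\ell t^{-1}+t^{-4}\e\omega,\qquad|\dot G|\lesssim t^{-2}X+t .
\]
Integrating, we find that the oscillations over $I$ satisfy
\[
\operatorname{osc}_I\beta\lesssim\ell^Ct^{-2/3}\e,\qquad\operatorname{osc}_IG\lesssim\ell^Ct^{2/3}\e .
\]
We claim that $\beta$ and $G$ themselves obey these bounds on $I$.

If $t_*\in I$, this follows from \eqref{data}. Otherwise $|I|=\tau$, and there are $t'$ and $t''$ in the first and last third of $I$ at which $Y\lesssim\ell\e$. Then $|G(t')|\lesssim\ell\mu^{-1/2}\e$, which proves the claim for $G$. Integrating \eqref{M3} gives
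\[
\Big|\int_{t'}^{t''}B\Big|\lesssim\ell t^2\e+\int_I(X+t^2+\ell^2\omega)\lesssim\ell t^2\e .
\]
By \eqref{Bbeta} the mean of $\beta$ over $[t',t'']$ is $O(\ell^Ct^{-2/3}\e)$, which proves the claim for $\beta$.

Now \eqref{Bbeta} yields $|B|\lesssim\ell^Ct^{-2/3}(\e+X)$ at time $t$. By \eqref{E2}, $X^2\lesssim\ell^C\e(\e+X)$, and the proposition follows.
\end{proof}

\section{Control of the scaling parameter}\label{sec:vir}

\begin{prop}\label{prop:vir}
We have $\dot V\ge\kappa b^2+2\kappa L-\frac12D-\e^2/\ell-O(\ell^2\omega)$.
\end{prop}

\begin{proof}
Write $\Gamma=\Gamma[n]$, with radial component $\Gamma_r$, and let $\mathcal A=\chi_2\,x\cdot\nabla+\frac12\dv(\chi_2x)$. By \eqref{tail},
\begin{equation}\label{ext}
\begin{gathered}
\|n\|_{r>R_1}+\|\Gamma/r\|_{r>R_1}\le CX+O(\ell t^{7/4}),\qquad\|\Xi\|\lesssim L,\\
\|\nabla\vp\|_{r>R_1}\lesssim t^{7/8},\qquad\|\nabla\vp\|_{r>R_2}\le X+O(t^{1.48}).
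\end{gathered}
\end{equation}

\textbf{Step 1}: \emph{the virial identities.} We have $\partial_t\Gamma=-u+\Gamma[e]$. Integration by parts in \eqref{sys} gives
\begin{align*}
\dot V_1&=\int(\chi_1+\tfrac12r\chi_1')|u|^2+\int\chi_1'\big(\tfrac12rn^2-2n\Gamma_r\big)+\la\Xi,\nabla(|\psi|^2-F)\ra+\cO,\\
\dot V_2&=2\int(\chi_2+r\chi_2')|\partial_r\vp|^2-\frac12\int|\vp|^2\Delta\dv(\chi_2x)\\
&\qquad-\int n\dv(\chi_2x|\vp|^2)-2\Re\la\mathcal S,\mathcal A\bar\vp\ra+\cO .
\end{align*}
The terms absorbed in $\cO$ come from $e$, $\partial_t\chi_1$ and $\partial_t\chi_2$. They are bounded respectively by $R_1t^2$, by $t^{-1}R_1(X+\ell t^{7/4})^2$, and by $t^{-1}(LR_2X+R_2^2X^2)$.

Since $\la q,\K_L\ra=0$ and $|r\chi_1'|\le2\delta_0$, \eqref{tail} and \eqref{ext} show that the first two integrals in $\dot V_1$ add up to at least $\kappa b^2-C\delta_0X^2-\cO$. Put $\hat\vp=\theta(x/R_2)\vp$. By Hardy's inequality and \eqref{ext}, the first two integrals in $\dot V_2$ add up to at least $2\|\nabla\hat\vp\|^2-C\delta_0X^2-\cO$.

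\textbf{Step 2}: \emph{the terms quadratic in $\vp$ and linear in $n$.} We have
\[
\la\Xi,\nabla|\vp|^2\ra=\int\chi_1n\,x\cdot\nabla|\vp|^2+2\int(\chi_1n+\chi_1'\Gamma_r)|\vp|^2 .
\]
Adding $-\int n\dv(\chi_2x|\vp|^2)$ gives $-2\int n|\vp|^2$, up to an error bounded by
\[
\int_{r>R_1}\big(|n|+|\Gamma|/r\big)\big(|\vp|^2+r|\vp||\nabla\vp|\big)\lesssim(X+\ell t^{7/4})\,t^{7/4}=\cO .
\]

\textbf{Step 3}: \emph{the terms containing the radiation.} Those containing $\zeta_k$ on $I_k$ are bounded by
\[
\|\tilde y\|\,\|r\zeta_k\|_\infty+\|\Xi\|\big(\|\zeta_k\|_\infty+\|\nabla\zeta_k\|_4\big)\big(1+\|\nabla\zeta_k\|\big)\lesssim\ell^2\omega .
\]
The term containing $S^\circ$ is $O(t^5)$. Both cutoffs are supported in $r\le\sqrt t$, so \eqref{B1} applies. It gives $\la\Xi,\nabla(|\psi^\circ|^2-F)\ra=O(LR_1^2)$, and it allows us to replace $\psi^\circ$ by $\mathsf c$ elsewhere at the cost $O(t^3)$. What remains is
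\[
2\mathsf c\Re\big(\la\Xi,\nabla\bar\vp\ra-\la n,\mathcal A\bar\vp\ra\big).
\]
Replacing $(n,\vp)$ by $(W_L^2,aW_L)$ costs $O(\ell LX+R_2X^2)$, and removing the cutoffs then costs $O(\ell L^3/R_1^2)$. By \eqref{id}, the resulting expression is a multiple of
\[
\la(x\cdot\nabla+2)W_L^2,W_L\ra+\la W_L^2,(x\cdot\nabla+2)W_L\ra=0 .
\]
Thus all terms in this step are $\cO+O(\ell^2\omega)$.

\textbf{Step 4}: \emph{the quadratic form.} Write $\hat\vp=\hat aW_L+\hat z$ with $\la\hat z,W_L^3\ra=0$. Then $|\hat a-a|\lesssim(L/R_2)^3$ and $z-\hat z=\vp-\hat\vp+(\hat a-a)W_L$, so that $\la yW_L,z-\hat z\ra=O(LX/R_2)=\cO$. Also $\int_{r>R_2}W_L^2|\vp|^2=\cO$. Hence
\[
2\|\nabla\hat\vp\|^2-2\int n|\vp|^2=2\la H_L\hat z,\bar{\hat z}\ra-2|a|^2g-4\Re\la yW_L,\hat z\ra+\cO .
\]
By \eqref{M4},
\[
2\frac d{dt}\Im\la\vp,\Theta_2\ra=2g\Re a+2\kappa L+2\Re\la yW_L,\hat z\ra+\cO+O(\omega).
\]
We add these two expressions. Since $g\le0$, we have $2g(\Re a-|a|^2)=-g(B+|a-1|^2)\ge-gB$. By \eqref{coer} and \eqref{Q},
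\[
2\la H_L\hat z,\bar{\hat z}\ra-2\Re\la yW_L,\hat z\ra\ge-\tfrac1{10}\|y\|^2\ge-\tfrac13\mathcal Q .
\]
For small $\delta_0$, \eqref{Q} and \eqref{E} give $\frac13\mathcal Q+C\delta_0X^2\le\frac12(D+BG+\e^2/\ell)$. Thus the derivative of the first three terms of $V$ is at least
\[
\kappa b^2+2\kappa L-\tfrac12D-B\big(g+\tfrac12G\big)-\frac{\e^2}{2\ell}-\cO-O(\ell^2\omega).
\]
By \eqref{M2} and \eqref{M3}, the derivative of the last term of $V$ equals
\[
\tfrac32\kappa_1^{-1}P^2+B\big(g+\tfrac12G\big)+\cO+O(\omega).
\]
Adding the two completes the proof.
\end{proof}

\begin{cor}\label{cor:boot}
Under \eqref{A1} and \eqref{A2}, all inequalities in \eqref{A1} are strict on $[t_*,T]$.
\end{cor}

\begin{proof}
For $X$ and $G$ this is Proposition~\ref{prop:point}. By Lemma~\ref{lem:size} and Proposition~\ref{prop:vir},
\[
\dot D=-\frac{\tilde b}{\tilde L}\big(\dot V-\kappa b^2-2\kappa L\big)+\frac{\cO}t\le\frac{1.2\,\e^2}t+O\Big(\frac{\ell^2\omega}t\Big),
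\]
where we used $0<\tilde b/\tilde L\le2.1/t$ and $D\le\e^2$. As $\e/t$ is non-decreasing, $\int_{t_*}^t\e^2\,dt'/t'\le\frac12\e(t)^2$. Since $D(t_*)=\cO$, \eqref{om} gives $D\le\frac34\e^2$.

Finally, \eqref{E} and Proposition~\ref{prop:point} give $|D|\lesssim\ell^C\e^2$. Hence $\tilde b=2\tilde L^{1/2}+O(\ell^C\e^2/t)$, and $\frac d{dt}\tilde L^{1/2}=1+O(\ell^C\e^2/t^2)$. Integrating from $t_*$ yields $|L-t^2|+t|b-2t|\lesssim\ell^C\e^2\ll t\e$.
\end{proof}

\section{Construction of the solution}\label{sec:con}

We use the local theory of \cite[Theorem 1.1, Sections 7 and 8]{CHN1}. The system is locally well-posed in $H^s\times H^l\times H^l$ for $(s,l)=(\frac12,0)$ and for $(s,l)=(j+1,j)$, $j\ge0$, with uniqueness in the class $\psi\in L^2_{\rm loc}W^{1/2,4}$. Each datum has a neighborhood on which the solutions exist on a common interval and depend continuously on the data. Higher regularity persists as long as the solution exists in $\mathcal H_0=H^{1/2}\times L^2\times L^2$. We also need the following lemma, proved in Section~\ref{sec:techcomp}.

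\begin{lem}\label{lem:comp}
There is an absolute constant $\e_0>0$ with the following property. Consider a radial $H^\infty$ solution on $[T_1,T_2)$, with $T_2-T_1\le1$, whose $\mathcal H$ norm is at most $M$. Suppose that $\|n(t)-W_{L(t)}^2\|\le\e_0$ for some $L(t)\in[M^{-1},1]$. Then the difference between $(n,v)(t)$ and the free wave with the same data at $T_1$ lies in a compact subset of $L^2\times L^2$ which depends only on $M$. Moreover
\[
\|\psi(t)\|_{r>2R}^2\le\|\psi(T_1)\|_{r>R}^2+CM^2/R .
\]
\end{lem}

\begin{prop}\label{prop:exist}
For each $m$ there is $\sigma\in[-1,1]$ such that the solution with data \eqref{data} exists on $[t_*,t_0]$ and satisfies \eqref{A1} and \eqref{A2} there.
\end{prop}

\begin{proof}
The hypotheses hold at $t_*$. Let $T(\sigma)\le t_0$ be the supremum of the times up to which the solution exists and they hold. By Lemma~\ref{lem:comp}, the trajectory on $[t_*,T(\sigma))$ is precompact in $\mathcal H_0$. So the solution continues smoothly beyond $T(\sigma)$.

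Suppose that $T(\sigma)<t_0$ for all $\sigma$. By Corollary~\ref{cor:boot}, \eqref{A1} persists slightly beyond $T(\sigma)$, so $|\mathcal N|=\ell\tau\e^2$ at $T(\sigma)$. By Lemma~\ref{lem:lyap}, the lower barrier $-\ell\tau\e^2$ cannot be reached from above, the upper barrier is crossed transversally, and $G\neq0$ at the crossing. All quantities, including the $L_k$, depend continuously on $\sigma$. Hence $T(\sigma)$ and the sign of $G(T(\sigma))$ are continuous in $\sigma$. But $T(\pm1)=t_*$, and the sign there is $\pm1$. This is a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Denote these solutions by $(\psi^m,n^m,v^m)$ and their radiation fields by $\psi^{*,m}$. By \eqref{A1} and Proposition~\ref{prop:en}, on $[t_m/2,t_0]$ we have
\begin{equation}\label{unif}
\|\nabla(\psi^m-\psi^{*,m}-W_{t^2})\|+\|\psi^m-\psi^{*,m}\|+\|n^m-W_{t^2}^2\|+\|v^m\|\lesssim t^{1/3}.
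\end{equation}
Pass to a subsequence along which every $L_k$ converges. Then $\psi^{*,m}(t)$ converges in $H^1$, for each $t>0$, to the function $\psi^*(t)$ given by \eqref{psistar} with the sum over all $k$ and the limiting $L_k$.

Fix $0<T_1<T_2<t_0$. At time $T_1$, \eqref{unif} places $(n^m,v^m)$ within $O(T_1^{1/3})$ of the fixed pair $(W_{T_1^2}^2,0)$. By Lemma~\ref{lem:comp}, the values of $(n^m,v^m)$ on $[T_2,t_0]$ lie, for large $m$, within $O(T_1^{1/3})$ of a compact set. As $T_1$ is arbitrary, they form a precompact set in $L^2\times L^2$. In the same way the values of $\psi^m$ are tight in $L^2$. They are bounded in $H^1$, hence precompact in $H^{1/2}$.

So, along a further subsequence, the data at $t_0$ converge in $\mathcal H_0$ to a limit which belongs to $\mathcal H$. The existence time is uniform on compact subsets of $\mathcal H_0$. Therefore the solutions converge in $\mathcal H_0$, locally uniformly on $(0,t_0]$, to a solution $(\psi,n,v)$. By persistence of regularity it lies in $C((0,t_0];\mathcal H)$. By weak lower semicontinuity it satisfies \eqref{unif} with $\psi^*$ in place of $\psi^{*,m}$. It blows up at $t=0$, since $n(t)$ has no limit in $L^2$.

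Define $\alpha=1$ outside the intervals $I_k$, and
\[
\alpha(t)=1+(\alpha_k-1)\,\chi\big(2|t-t_k|/d_k\big)\,A_k\big((t-t_k)/L_k^2\big),\qquad t\in I_k .
\]
This function has the stated properties. Let $\alpha^{(k)}$ equal $\alpha-1$ on $I_k$ and zero elsewhere. By Lemma~\ref{lem:amp}(a) and $|\rho_k-1|\le t_k^{1/4}$,
\[
\sup_t\big\|\nabla\big(\zeta_k(t)-\alpha^{(k)}(t)W_{t^2}\big)\big\|\lesssim2^{-k}+t_k^{1/5}.
\]
For fixed $k$ we have $\zeta_k(t)\to\zeta_k^{\rm in}(0)$ in $H^1$ as $t\to0$. By dominated convergence, $\psi^*(t)-(\alpha(t)-1)W_{t^2}\to\psi_0$ in $\dot H^1$, and $\psi^*(t)\to\psi_0$ in $L^2$. Together with \eqref{unif} this proves the asymptotics. The value of the energy follows by letting $t\to0$ along times at which $\alpha=1$.
\end{proof}

\section{Technical details}\label{sec:tech}

\subsection{Choice of the times $t_k$ and proof of Lemma~\ref{lem:rad}}\label{sec:techrad}

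Let $C_k$ denote constants depending only on $\delta_0$, on $\alpha_k$, on the output of Lemma~\ref{lem:amp} at step $k$, and on the steps $j<k$. Finitely many of them occur below, and they include $K$ and $K|\alpha_k-1|$. We take $t_k$ so small that all of them are at most $\log(1/t_k)$, that $t_k\le t_{k-1}^2$ for $k\ge2$, and that Lemma~\ref{lem:amp}(a) applies whenever $|\rho-1|\le t_k^{1/4}$. There are at most $\ell$ indices with $t_k\ge2t$, and $C_k\le\ell$ for these. Sums of positive powers of the remaining $t_k$ are dominated by their first term.

By Lemma~\ref{lem:amp}(b), for $i,j\le2$ and $2\le p\le\infty$,
\begin{equation}\label{zp}
\|\partial_t^i\nabla^j\zeta_k\|_p\le C_k\,t_k^{-2-4i-2j+8/p}\la s_k\ra^{-2+4/p},\qquad\|r\partial_t^i\zeta_k\|_\infty\le C_kt_k^{-4i}\la s_k\ra^{-1}.
\end{equation}
This gives the claims on $I_k$. For $t\notin I_k$ we have $|s_k|\ge t_k^{\gamma-2}$. Then $\|\zeta_k\|_\infty\le t_k$ by \eqref{zp}, and $\|\zeta_k\|_{H^1}\le C2^{-k}\delta_0+t_k$ by Lemma~\ref{lem:amp}(a). This gives the global bounds on $\psi^\circ$.

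The first term of $\Phi(s_k,x/t_k^2)$ is supported in $r\ge|t-t_k|/(Kt_k^2)$. For $t\notin I_k$ this region does not meet $r\le\sqrt t$. So $\zeta_k$ and its derivatives of order at most two are $O(t_k^{100})$ for $r\le\sqrt t$. If $t_k\ge2t$, radial symmetry gives $|\zeta_k(t,x)-\zeta_k^{\rm in}(0,0)|+r|\nabla\zeta_k|\lesssim t_k^{100}t$ there. For the other $k$, including $k>m$, we use $t_k^{100}\lesssim t\,t_k$. Since $\psi_0(0)=\mathsf c$, this proves \eqref{B1}.

Write $|\psi^*|^2=|\psi^{\rm b}|^2+\sum_kF_k$, where
\[
F_k=|\zeta_k|^2+2\Re(\zeta_k\bar\psi_{<k}),\qquad\psi_{<k}=\psi^{\rm b}+\sum_{j<k}\zeta_j .
\]
For $t\le1$, the function $\psi_{<k}$ and its derivatives of order at most two are bounded by $C_k\la x\ra^{-100}$. Hence
\[
\|\nabla F_k\|\le C_k\big(t_k^{-2}\la s_k\ra^{-2}+\la t_k^2s_k\ra^{-2}\big),\qquad\int_0^1\|\nabla F_k\|\,dt\le C_kt_k^2 .
\]
For $t\le t_k/2$ we have $|s_k|\sim t_k^{-3}$, and $\zeta_k$ is concentrated at distance $\gtrsim1/(Kt_k)$ from the origin. The cross term in $F_k$ is then $O(t_k^{50})$ in the norms we need, and \eqref{zp} gives
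\[
\|F_k\|_{H^2\cap W^{2,\infty}}\le C_kt_k^2,\qquad\|\partial_t\nabla F_k\|\le C_k .
\]
This proves the bound on $F$. It also shows that $\int_0^t\|\nabla(F_k-F_k(0))\|\,dt'\le C_k\min(t,t_k)^2$, which gives the first part of \eqref{B2}. The second part follows by integrating $\|\partial_t\zeta_k\|_\infty\le C_kt_k^2|t-t_k|^{-2}$ over the complement of $I_k$.

Finally, $S_k=0$ for $t\le t_k^-$. For $t\notin I_k$, Lemma~\ref{lem:amp}(b) gives
\[
\|S_k\|_{4/3}+\|rS_k\|+t_k^4\|\partial_tS_k\|_{4/3}\le C_k|s_k|^{-3}.
\]
As $|s_k|\ge t_k^{\gamma-2}$, this proves \eqref{B3}.\qed

\subsection{Proof of Lemma~\ref{lem:comp}}\label{sec:techcomp}

The argument is a simple version of the normal form method of \cite{BGHN}. Let $P_\lambda$, for dyadic $\lambda\ge1$, be the inhomogeneous Littlewood--Paley projections. Write $\psi_\lambda=P_\lambda\psi$, $\psi_{\ll\lambda}=P_{\le\lambda/16}\psi$ and $\psi_{\gtrsim\lambda}=\psi-\psi_{\ll\lambda}$. We work on a compact interval $[T_1,T']$, where
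\[
\mathfrak S=\sup_\lambda\lambda^{3/4}\|\psi_\lambda\|_{L^2L^4}<\infty .
\]
Since $\|n\|\le C$, Bernstein's inequality and the equation give
\begin{equation}\label{bern}
\begin{gathered}
\|\psi_{\gtrsim\lambda}\|_{L^2L^4}\le C\lambda^{-3/4}\mathfrak S,\qquad\|\partial_t\psi_{\ll\lambda}\|_{L^2L^4}\le C\lambda^{5/4}\mathfrak S,\\
\|\psi_{\ll\lambda}\|_{L^2L^\infty}+\|P_{\le16\lambda}(n\psi)\|_{L^2L^2}\le C\lambda^{1/4}\mathfrak S .
\end{gathered}
\end{equation}
Let $\lambda$ be large in terms of $M$, so that $\|n_{\sim\lambda}\|\le C\e_0$. Put $U_\lambda=P_\lambda(n_{\sim\lambda}\psi_{\ll\lambda})$. Then
\[
(i\partial_t+\Delta)(\psi_\lambda+\Delta^{-1}U_\lambda)=-P_\lambda(n\psi_{\gtrsim\lambda})+i\Delta^{-1}\partial_tU_\lambda .
\]
We have $\|W_L^2\psi_{\gtrsim\lambda}\|_{L^1L^2}+\|\psi_\lambda\|_{L^\infty L^2}+\|\Delta^{-1}U_\lambda\|_{L^\infty L^2}\le C_M\lambda^{-1}$. Using \eqref{bern} and $\|\partial_tn_{\sim\lambda}\|\le C\lambda M$, each of
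\[
\|(n-W_L^2)\psi_{\gtrsim\lambda}\|_{L^2L^{4/3}},\qquad\|\Delta^{-1}\partial_tU_\lambda\|_{L^2L^{4/3}},\qquad\|\Delta^{-1}U_\lambda\|_{L^2L^4}
\]
is at most $C\e_0\lambda^{-3/4}\mathfrak S+C_M\lambda^{-1}$. The endpoint Strichartz estimate \cite{KT} yields $\mathfrak S\le C_M+C\e_0\mathfrak S$. Hence $\mathfrak S\le C_M$ if $\e_0$ is small.

In the variable $n+i|\nabla|^{-1}\partial_tn$, the difference considered in the lemma is
\[
\mathcal D(t)=i\int_{T_1}^te^{-i(t-t')|\nabla|}|\nabla||\psi|^2\,dt' .
\]
For large $\lambda$ we have $P_\lambda|\psi|^2=P_\lambda|\psi_{\gtrsim\lambda}|^2+2\Re P_\lambda(\psi_{\sim\lambda}\bar\psi_{\ll\lambda})$. By \eqref{bern}, the first term contributes at most $C_M\lambda^{-1/2}$ to $\|P_\lambda\mathcal D\|$. In the second we substitute
\[
\psi_{\sim\lambda}=-\Delta^{-1}\big(i\partial_t\psi_{\sim\lambda}+P_{\sim\lambda}(n\psi)\big)
\]
and integrate by parts in time. The contribution is at most a constant times
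\[
\frac{\|\psi\|_{L^\infty L^4}^2}\lambda+\|\psi_{\sim\lambda}\|_{L^2L^4}\Big(\|\psi\|_{L^2L^4}+\frac{\|\partial_t\psi_{\ll\lambda}\|_{L^2L^4}}\lambda\Big)+\frac{\|P_{\sim\lambda}(n\psi)\|_{L^2L^2}\|\psi_{\ll\lambda}\|_{L^2L^\infty}}\lambda ,
\]
which is again at most $C_M\lambda^{-1/2}$. Low frequencies are bounded using $\|\psi\|_4\le CM$. Thus the difference is bounded in $H^{1/4}$.

By the radial Sobolev inequality, $\|\nabla|\psi|^2\|_{r>R}\le CM^2R^{-3/2}$. By finite speed of propagation for $(n,v)$, the $L^2$ norm of the difference on $r>R+1$ obeys the same bound. This proves compactness. The last claim follows from
\[
\Big|\frac d{dt}\int\big(1-\chi(x/R)\big)|\psi|^2\Big|\le CM^2/R .
\]
This completes the proof.\qed

\end{document}
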